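\documentclass[12pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\sgn}{{\sf sign}}
\newcommand{\ch}{{\sf charge}}
\newcommand{\Lip}{{\rm Lip}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}[corollary]{Proposition}
\newtheorem{claim}[corollary]{Claim}
\newtheorem{remark}[corollary]{Remark}
\newtheorem{problem}[corollary]{Problem}
\newtheorem*{JMS}{Theorem (Johnson, Maurey and Schechtman \cite{JMS09})}

\begin{document}

\title{Bi-Lipschitz Bijection between $L_p$ and $L_p\oplus L_1$ for $0<p<1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
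We show that for every $0<p<1$ the space $L_p$, with its usual metric $\int|f-g|^p$, is bi-Lipschitz equivalent to $L_p\oplus L_1$. The bijection is explicit, and both of its Lipschitz constants are at most $154$.

\medskip

It follows that $L_p$ is not determined by its uniform structure. This answers the uniqueness problem for $L_p$ negatively in the whole non-locally convex range. In fact, infinitely many mutually non-isomorphic quasi-Banach spaces are uniformly homeomorphic to $L_p$, and having no nonzero continuous functional is not a uniform invariant. The proof rests on an idea of Benjamini, Cohen and Shinkar: in the bracket-matching partition of the Boolean cube, nearby points lie on chains that stay close.

\medskip

We also prove a converse. If a Banach space $E$ is complemented in its bidual, then $L_p\oplus E$ is uniformly homeomorphic to $L_p$ exactly when $E$ is isomorphic to a complemented subspace of $L_1$. Finally, we obtain a bi-Lipschitz bijection between the infinite Boolean cube and the integer lattice of $\ell_1$.
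\end{abstract}

\tableofcontents

\section{Introduction}

The real spaces $L_1=L_1[0,1]$ and $L_p=L_p[0,1]$, $0<p<1$, are very different as linear spaces. The continuous functionals on $L_1$ separate points, while by a theorem of Day~\cite{Day40} the only continuous functional on $L_p$ is zero. In particular no Banach space, not even the real line, is a direct summand of $L_p$. The space $L_p$ is a quasi-Banach space, and its topology and uniform structure are given by the metric
\[
d_p(f,g)=\int_0^1|f-g|^p .
\]

A basic question of nonlinear functional analysis is whether a classical space can be recognized from its uniform structure alone (see \cite{JLS96} and \cite[Chapter 10]{BL00}). Two spaces are \emph{uniformly homeomorphic} if there is a bijection between them that is uniformly continuous in both directions. For the spaces $L_p$ the question reads as follows.

\begin{problem}\label{prob:main}
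Let $X$ be a quasi-Banach space that is uniformly homeomorphic to $L_p$. Must $X$ be linearly isomorphic to $L_p$?
\end{problem}

\noindent
We are concerned with the range $0<p<1$, whose nonlinear classification was studied in \cite{We92,Al08,AK09,AB15}. We know of no earlier answer for any such $p$.

The first candidate for a counterexample is $L_p\oplus\R$. To split a line off $L_p$, one would naturally move along the lines $\{f+t : t\in\R\}$. These are badly distorted, because $d_p(f,f+t)=|t|^p$, and no functional is available to serve as a coordinate on them. A better way to move is to change the sign of $f$ on a growing set, which can be done at unit speed. The difficulty is to choose that set so that the move can be undone and depends on $f$ in a Lipschitz way.

\subsection{Our Results}

All products of metric spaces carry the sum of the metrics. Thus $L_p\oplus E$, for a Banach space $E$, has the metric $d_p(f,g)+\|x-y\|$, which induces its uniform structure as a quasi-Banach space. We write $Y\simeq Y'$ if there is a bi-Lipschitz bijection between $Y$ and $Y'$.

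The proof uses little about the function $t^p$, so we state the result for Orlicz spaces. Let $\varphi$ be a concave increasing bijection of $[0,\infty)$. The space $L_\varphi(\mu)$ consists of the functions with $\int\varphi(|f|)\,d\mu<\infty$, and has the metric $d(f,g)=\int\varphi(|f-g|)\,d\mu$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $X$ be $L_\varphi[0,1]$ or $L_\varphi(0,\infty)$. There is a bijection $\Psi\colon X\to X\oplus L_1$ with
\[
\Lip(\Psi)\le154\qquad\text{and}\qquad\Lip(\Psi^{-1})\le154 .
\]
\end{theorem}

\noindent
Taking $\varphi(t)=t^p$ answers Problem~\ref{prob:main} in the negative.

\begin{corollary}[$L_p$ is not determined by its uniform structure]\label{cor:main}
Let $0<p<1$. Then $L_p\simeq L_p\oplus E$ for every Banach space $E$ isomorphic to a complemented subspace of $L_1$. In particular, the quasi-Banach spaces
\[
L_p,\quad L_p\oplus\R,\quad L_p\oplus\R^2,\quad\dots,\quad L_p\oplus\ell_1,\quad L_p\oplus L_1
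\]
are all uniformly homeomorphic, and no two of them are isomorphic.
\end{corollary}

\noindent
Indeed, $L_1$ is isomorphic to $L_1\oplus E$ by the decomposition method of Pe\l czy\'nski~\cite{Pe60}. Hence
\[
L_p\simeq L_p\oplus L_1\simeq L_p\oplus L_1\oplus E\simeq L_p\oplus E .
\]
By Day's theorem, the common kernel of all continuous functionals on $L_p\oplus E$ is $L_p$. The quotient by this kernel is $E$, so $E$ is an isomorphic invariant of $L_p\oplus E$. We see also that neither triviality of the dual nor the Banach envelope is preserved by uniform homeomorphisms.

\begin{remark}
The bijections in Corollary~\ref{cor:main} cannot be Lipschitz for the quasi-norms when $E\neq\{0\}$. The metric $d_p$ is geodesic, as the paths $\tau\mapsto f+(g-f)1_{[0,\tau]}$ show. By subdividing a geodesic, one sees that every $G\colon L_p\to\R$ with $|G(f)-G(g)|\le C\,d_p(f,g)^{1/p}$ is constant.
\end{remark}

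\paragraph{Which Banach spaces can be absorbed.}
For reflexive spaces, dual spaces, and more generally spaces complemented in their biduals, the condition on $E$ in Corollary~\ref{cor:main} is necessary.

\begin{theorem}\label{thm:converse}
Let $0<p<1$, and let $E$ be a Banach space that is complemented in $E^{**}$. Then $L_p\oplus E$ is uniformly homeomorphic to $L_p$ if and only if $E$ is isomorphic to a complemented subspace of $L_1$.
\end{theorem}

\noindent
For example, $L_p$ does not absorb $\ell_2$, although it contains a linear copy of it.

\paragraph{The infinite Boolean cube.}
Let $\mathcal{H}$ be the set of finite subsets of $\N$ with the Hamming distance. Let $\Lambda$ be the set of finitely supported integer sequences with the $\ell_1$ distance. The discrete form of our argument gives the following.

\begin{proposition}\label{prop:cube}
$\mathcal{H}\simeq\Lambda$.
\end{proposition}

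\subsection{The Nonlinear Classification of Quasi-Banach Spaces}

Among Banach spaces, the uniform structure determines $\ell_p$ for $1<p<\infty$, by a theorem of Johnson, Lindenstrauss and Schechtman~\cite{JLS96}. It does not determine every space. Non-isomorphic uniformly homeomorphic pairs were found by Aharoni and Lindenstrauss~\cite{AL78} and, in the separable case, by Ribe~\cite{Ri84}. A recent preprint~\cite{OAI26} gives separable Banach spaces that are bi-Lipschitz equivalent but not isomorphic.

Less is known without local convexity. Weston~\cite{We92} distinguished $L_p$ from $\ell_q$ uniformly for $0<p,q\le1$. Albiac~\cite{Al08} and Albiac and Baudier~\cite{AB15} studied Lipschitz equivalences and embeddings among these spaces. The closest earlier result that we know is due to Albiac and Kalton~\cite{AK09}, who constructed separable quasi-Banach spaces that are Lipschitz isomorphic but not linearly isomorphic. Their examples are built from Arens--Eells $p$-spaces and do not concern $L_p$ itself. They come from a linear quotient map with a Lipschitz section. That method cannot split $\R$ or $L_1$ off $L_p$, since there is no nonzero operator from $L_p$ to a Banach space.

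\subsection{Proof Overview}

Read a binary word as a string of brackets, with $1$ opening and $0$ closing. After the matched pairs are removed, a word of the form $0^a1^b$ remains. Flipping the unmatched symbols one by one moves the original word along a chain, and these chains form the partition of De~Bruijn, Tengbergen and Kruyswijk~\cite{BTK51,GK76}. Benjamini, Cohen and Shinkar~\cite{BCS13} discovered that neighbouring words lie on chains that remain at bounded distance. Sliding along the chains is therefore a Lipschitz operation, and they used it to map the cube onto the Hamming ball. This is the key idea of our proof.

We apply it to the signs of a function $f$, giving the sign at the point $t$ the weight $\varphi(|f(t)|)$. Finite chains would not give a product decomposition, since their lengths vary and may vanish. We therefore first add a fixed background to $f$, with infinitely much negative weight on the left and infinitely much positive weight on the right. Then every chain is a full line. Sliding only changes signs, so it is Lipschitz for the metric of $L_\varphi$. The excess of positive over negative weight is a nonlinear Lipschitz coordinate along the chains, and we get $X\simeq\R\times Y$ for some metric space $Y$. Applying this bijection pointwise to $X$-valued functions turns $\R$ into $L_1$. The identity $L_1=L_1\oplus L_1$ then eliminates the unknown factor.

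Several of the tools are classical. Continuous bracket matching is Pitman's transform~\cite{Pi75}, and the sliding maps are a two-sided version of Littelmann's root operators~\cite{Li94,BBO05}. Claim~\ref{claim:lip} is proved by the standard comparison principle for Skorokhod reflection, together with the order argument of Crandall and Tartar~\cite{CT80}. The last step is Pe\l czy\'nski's method~\cite{Pe60}.

\section{Proof of the Main Theorem}

Section~\ref{sec:partition} defines the chains and states three claims about them. Section~\ref{sec:line} uses them to split a line off $X$, and Section~\ref{sec:proof} deduces Theorem~\ref{thm:main}. The claims are proved in Section~\ref{sec:claims}. Functions that agree almost everywhere are identified.

\subsection{The Bracket Partition on the Line}\label{sec:partition}

A \emph{word} is a measurable function $u\colon\R\to\R$ such that $u-\sgn\in L_1(\R)$, where $\sgn(t)$ is the sign of $t$. Let $\W$ be the set of words, with the metric $\|u-v\|_1$. For $u\in\W$ define
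\[
\ch(u)=\frac12\int_\R(u-\sgn),\qquad
F_u(t)=|t|+\int_{-\infty}^t(u-\sgn),\qquad
m_u=\min_{\R}F_u .
\]
The path $F_u$ has derivative $u$ and tends to $+\infty$ at both ends, so the minimum exists. Note that $|m_u-m_v|\le\sup|F_u-F_v|\le\|u-v\|_1$.

The unmatched closing brackets of $u$ are the places where $F_u$, read from the left, reaches a new minimum. For $\lambda\in\R$ we record those below the level $\lambda$ by
\[
R_{u,\lambda}(t)=\max_{r\le t}\,\bigl(\lambda-F_u(r)\bigr)^+ .
\]
This function is nondecreasing. It vanishes near $-\infty$ and equals $(\lambda-m_u)^+$ near $+\infty$. For $t<t'$ we have $R_{u,\lambda}(t')-R_{u,\lambda}(t)\le\int_t^{t'}|u|$, so it is absolutely continuous. Its derivative $\rho_{u,\lambda}$ therefore satisfies
\begin{equation}\label{eq:mass}
\rho_{u,\lambda}\ge0,\qquad\int_\R\rho_{u,\lambda}=(\lambda-m_u)^+ .
\end{equation}

The \emph{mirror image} of $u$ is $\tilde u(t)=-u(-t)$. Taking mirror images is an isometric involution of $\W$ that changes the sign of the charge. For $h\ge0$ define the \emph{sliding maps}
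\[
T_hu=u+2\rho_{u,\,m_u+h},\qquad T_{-h}u=\widetilde{T_h\tilde u}.
\]
Informally, $T_h$ flips the last $h$ units of unmatched closing brackets, and $T_{-h}$ flips the first $h$ units of unmatched opening brackets. For example, $(T_h\,\sgn)(t)=\sgn(t+h)$. By \eqref{eq:mass}, for every $h\in\R$ the map $T_h$ sends $\W$ to $\W$, and
\begin{equation}\label{eq:charge}
\ch(T_hu)=\ch(u)+h,\qquad\|T_hu-u\|_1=2|h| .
\end{equation}

\begin{claim}[Sliding changes only signs]\label{claim:flip}
For all $u\in\W$ and $h\in\R$ we have $|T_hu|=|u|$.
\end{claim}

\begin{claim}[Sliding can be undone]\label{claim:inverse}
For all $h\in\R$, the map $T_{-h}T_h$ is the identity.
\end{claim}

\begin{claim}[Nearby chains stay close]\label{claim:lip}
For all $u,v\in\W$ and $h,k\in\R$,
\[
\|T_hu-T_kv\|_1\le5\|u-v\|_1+2|h-k| .
\]
\end{claim}

\noindent
By \eqref{eq:charge} and Claim~\ref{claim:inverse}, the \emph{chains} $\{T_hv:h\in\R\}$, where $v$ ranges over the words of charge zero, partition $\W$.

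\subsection{Splitting Off a Line}\label{sec:line}

Two non-atomic $\sigma$-finite standard measure spaces with the same total mass are isomorphic. We may therefore assume that $X=L_\varphi(\R,w(t)\,dt)$, where $w$ is a positive probability density in the case of $[0,1]$, and $w=1$ in the case of $(0,\infty)$.

Let $M(a)=\sgn(a)\,\varphi(|a|)$, which is an odd bijection of $\R$. We need two inequalities. For all real $a,b$, and all $a'\in\{a,-a\}$ and $b'\in\{b,-b\}$,
\begin{align}
|M(a)-M(b)|&\le2\varphi(|a-b|),\label{eq:M1}\\
\varphi(|a'-b'|)&\le\varphi(|a-b|)+|M(a')-M(b')| .\label{eq:M2}
\end{align}
Both follow because $\varphi$ is increasing and subadditive. If $ab\ge0$, the left side of \eqref{eq:M1} is at most $\varphi(|a-b|)$. Otherwise it equals $\varphi(|a|)+\varphi(|b|)$, and each term is at most $\varphi(|a-b|)$. For \eqref{eq:M2}, if $a'b'\ge0$ then $|a'-b'|=\bigl||a|-|b|\bigr|\le|a-b|$. Otherwise
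\[
\varphi(|a'-b'|)\le\varphi(|a'|)+\varphi(|b'|)=|M(a')-M(b')| .
\]

Define the \emph{background} $\sigma(t)=M^{-1}\bigl(\sgn(t)/w(t)\bigr)$, and let $\A=\sigma+X$. The function $\sigma$ is not in $X$, but $\A$ with the metric $d(f,g)=\int\varphi(|f-g|)\,w$ is an isometric copy of $X$. For a measurable function $f$ put $Uf=w\cdot M(f)$. Then $U$ is a bijection of the set of measurable functions, and $U\sigma=\sgn$. By \eqref{eq:M1}, it maps $\A$ into $\W$, with
\begin{equation}\label{eq:U}
\|Uf-Ug\|_1\le2\,d(f,g).
\end{equation}
The inverse of $U$ need not be Lipschitz. Nevertheless, the sliding maps can be transferred to $\A$.

\begin{proposition}\label{prop:line}
Let $\kappa(f)=\ch(Uf)$ and $Y=\{f\in\A:\kappa(f)=0\}$. There is a bijection $\Theta\colon\A\to\R\times Y$ with $\Theta(\sigma)=(0,\sigma)$, $\Lip(\Theta)\le14$ and $\Lip(\Theta^{-1})\le11$.
\end{proposition}

\begin{proof}
For $f\in\A$ and $h\in\R$ let $S_hf=U^{-1}T_hUf$. By Claim~\ref{claim:flip} and the oddness of $M$, at almost every point $S_hf$ equals $f$ or $-f$. Multiply \eqref{eq:M2} by $w$ and integrate. Using Claim~\ref{claim:lip} and \eqref{eq:U}, we get for all $f,g\in\A$
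\begin{equation}\label{eq:S}
d(S_hf,S_kg)\le d(f,g)+\|T_hUf-T_kUg\|_1\le11\,d(f,g)+2|h-k| .
\end{equation}
Taking $g=f$ and $k=0$ shows that $d(S_hf,f)<\infty$, so $S_hf\in\A$.

By Claim~\ref{claim:inverse} and \eqref{eq:charge}, the map $S_{-h}S_h$ is the identity and $\kappa(S_hf)=\kappa(f)+h$. Hence
\[
\Theta(f)=\bigl(\kappa(f),\,S_{-\kappa(f)}f\bigr)
\]
is a bijection onto $\R\times Y$, with inverse $(h,y)\mapsto S_hy$. By \eqref{eq:U}, the function $\kappa$ is $1$-Lipschitz. Now \eqref{eq:S} gives $\Lip(\Theta)\le1+11+2$ and $\Lip(\Theta^{-1})\le11$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V$ be a separable metric space with a base point $v_0$. Write $\LL(V)$ for the space of Borel maps $v\colon[0,1]\to V$ with $\int d(v(\tau),v_0)\,d\tau<\infty$, with the metric $\int d(v(\tau),v'(\tau))\,d\tau$. A bi-Lipschitz bijection $V\to V'$ that preserves base points induces, by composition, a bijection $\LL(V)\to\LL(V')$ with the same bounds on its Lipschitz constants.

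We use four isometries. Clearly $\LL(V\times V')=\LL(V)\times\LL(V')$ and $\LL(\R)=L_1$. Cutting $[0,1]$ in half gives $L_1=L_1\times L_1$. Finally, by Fubini's theorem $\LL(X)$ is $L_\varphi$ of the product of $w(t)\,dt$ with Lebesgue measure on $[0,1]$. This measure is non-atomic and has the same total mass as $w(t)\,dt$, so $\LL(X)$ is isometric to $X$.

Identify $\A$ with $X$, and take $\sigma$ as the base point of $\A$ and of $Y$. Proposition~\ref{prop:line} now yields a bijection
\[
\Phi\colon X\to L_1\times\LL(Y),\qquad\Lip(\Phi)\le14,\quad\Lip(\Phi^{-1})\le11 .
\]
Let $\Psi$ be the composition
\[
X\xrightarrow{\ \Phi\ }L_1\times\LL(Y)=L_1\times\bigl(L_1\times\LL(Y)\bigr)\xrightarrow{\ {\rm id}\times\Phi^{-1}\ }L_1\times X .
\]
Both $\Psi$ and its inverse have Lipschitz constant at most $14\cdot11=154$.
\end{proof}

\subsection{Proof of the Deferred Claims}\label{sec:claims}

We start with a formula for the increments of $R_{u,\lambda}$. Put
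\begin{equation}\label{eq:Q}
Q_{u,\lambda}(t)=F_u(t)+R_{u,\lambda}(t)-\lambda
=\max\Bigl\{F_u(t)-\lambda,\ \max_{r\le t}\bigl(F_u(t)-F_u(r)\bigr)\Bigr\}\ge0 .
\end{equation}
For $t<t'$, the value $R_{u,\lambda}(t')$ is the larger of $R_{u,\lambda}(t)$ and $\max_{t\le r\le t'}(\lambda-F_u(r))$. Hence
\begin{equation}\label{eq:inc}
R_{u,\lambda}(t')-R_{u,\lambda}(t)=\Bigl(\max_{t\le r\le t'}\bigl(F_u(t)-F_u(r)\bigr)-Q_{u,\lambda}(t)\Bigr)^+ .
\end{equation}

\begin{proof}[Proof of Claim~\ref{claim:flip}]
By symmetry we may assume $h\ge0$. Let $\lambda=m_u+h$. By \eqref{eq:inc} and continuity, $R_{u,\lambda}$ is locally constant on the open set $\{Q_{u,\lambda}>0\}$, so $\rho_{u,\lambda}=0$ there. The function $Q_{u,\lambda}$ is locally absolutely continuous, so its derivative $u+\rho_{u,\lambda}$ vanishes almost everywhere on its zero set. Thus $T_hu=u$ on the first set and $T_hu=-u$ on the second.
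\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:inverse}]
Taking mirror images interchanges $T_h$ and $T_{-h}$, so we may assume $h\ge0$. Let $F=F_u-m_u$ and $A(t)=\min_{r\le t}F(r)$. The function $A$ is continuous and decreases weakly from $+\infty$ to $0$. For each $a\ge0$, at the first time $r$ with $F(r)=a$ we also have $A(r)=a$.

The word $T_hu$ is the derivative of $G=F+2(h-A)^+$. Since $F\ge A$,
\begin{equation}\label{eq:G}
G\ge A+2(h-A)^+=h+|A-h|,\qquad\text{with equality wherever }F=A .
\end{equation}
It follows that $\min G=h$. Let $B(t)=\min_{r\ge t}G(r)$. By the definition of $T_{-h}$, the word $T_{-h}T_hu$ is the derivative of $G+2(2h-B)^+$. We will show that
\begin{equation}\label{eq:B}
(2h-B)^+=h-(h-A)^+ .
\end{equation}
Then $G+2(2h-B)^+=F+2h$, whose derivative is $u$, as required.

Fix $t$ and let $a=A(t)$. For $r\ge t$ we have $A(r)\le a$, so \eqref{eq:G} gives $B(t)\ge h+(h-a)^+$. If $a=0$, both sides of \eqref{eq:B} vanish at $t$. If $a>0$, then for every $a'\in[0,a)$ there is $r>t$ with $F(r)=A(r)=a'$. By \eqref{eq:G},
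\[
B(t)\le h+\inf_{0\le a'<a}|a'-h|=h+(h-a)^+ .
\]
So $B(t)=h+(h-a)^+$, which gives \eqref{eq:B}.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:lip}]
We first show that for all $u,v\in\W$ and $\lambda,\mu\in\R$,
\begin{equation}\label{eq:contraction}
\|\rho_{u,\lambda}-\rho_{v,\mu}\|_1\le\|u-v\|_1+|\lambda-\mu| .
\end{equation}
Suppose that $u\le v$ and $\lambda\ge\mu$. Then $F_u\le F_v$, and every increment of $F_u$ is at most the corresponding increment of $F_v$. By \eqref{eq:Q} we have $Q_{u,\lambda}\le Q_{v,\mu}$. By \eqref{eq:inc}, every increment of $R_{u,\lambda}$ is then at least the corresponding increment of $R_{v,\mu}$. Thus $\rho_{u,\lambda}\ge\rho_{v,\mu}$, and \eqref{eq:mass} gives
\[
\|\rho_{u,\lambda}-\rho_{v,\mu}\|_1=(\lambda-m_u)^+-(\mu-m_v)^+\le(\lambda-\mu)+\|u-v\|_1 .
\]
In general, compare both $(u,\lambda)$ and $(v,\mu)$ with $(\min(u,v),\max(\lambda,\mu))$. The two bounds add up to \eqref{eq:contraction}.

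Now let $h,k\ge0$, and apply \eqref{eq:contraction} with $\lambda=m_u+h$ and $\mu=m_v+k$. Since $|\lambda-\mu|\le\|u-v\|_1+|h-k|$, we get
\[
\|T_hu-T_kv\|_1\le\|u-v\|_1+2\bigl(2\|u-v\|_1+|h-k|\bigr).
\]
The case $h,k\le0$ follows by symmetry. If $h$ and $k$ have opposite signs, then \eqref{eq:charge} bounds the left side by $2|h|+\|u-v\|_1+2|k|=\|u-v\|_1+2|h-k|$.
\end{proof}

\section{The Banach Spaces Absorbed by $\boldsymbol{L_p}$}

In this section we prove Theorem~\ref{thm:converse}. Fix $0<p<1$. We show that finite pieces of $L_p$ factor through $\ell_1$ by Lipschitz maps, and then linearize using the following known result.

\begin{JMS}
Let $T\colon F\to G$ be a linear map between finite-dimensional normed spaces. Suppose that $T=\beta\circ\alpha$, where $\alpha\colon F\to Z$ and $\beta\colon Z\to G$ are Lipschitz and $Z$ is a separable Banach space. Then for every $\varepsilon>0$, the map $T$ factors linearly through $L_1([0,1];Z)$, with the product of the two norms at most $(1+\varepsilon)\Lip(\alpha)\Lip(\beta)$.
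\end{JMS}

\noindent
The next claim uses the familiar embedding into random trees given by a shifted dyadic grid.

\begin{claim}\label{claim:trees}
There is a constant $K_p$ with the following property. For every finite set $D\subset L_p$ of simple functions there are a finite-dimensional $\ell_1$ space $Z$, a $K_p$-Lipschitz map $J\colon D\to Z$, and a $2$-Lipschitz map $\Gamma\colon Z\to L_p$, such that $\Gamma J$ is the identity on $D$.
\end{claim}

\begin{proof}
Partition $[0,1]$ into sets $I_1,\dots,I_n$ of positive measure on which all members of $D$ are constant. Let $V\subset\R$ be the finite set of their values. Choose integers $k_0<N$ such that $2^{k_0}$ is smaller than every gap in $V$, and $2^N$ is at least the diameter of $V$.

For $\omega$ uniform in $[0,2^N)$ define a metric tree $\mathcal{T}_\omega$. Its nodes at level $k$, for $k_0\le k\le N$, are the nonempty sets $V\cap(\omega+[j2^k,(j+1)2^k))$ with $j\in\Z$. Its root is $V$, at level $N+1$. Each node at level $k\le N$ is joined, by a segment of length $2^{kp}$, to the node at level $k+1$ that contains it. The leaves are the points of $V$. The expected distance between two leaves $a$ and $b$ is at most
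\[
2\sum_{k\in\Z}2^{kp}\min\bigl(1,\,2^{-k}|a-b|\bigr)\le K_p|a-b|^p .
\]
Only finitely many trees occur, so we may let $\omega$ range over a finite set, with positive probabilities $\pi_\omega$.

Send each node to the constant function whose value is the least element of that node. The ends of a segment of length $2^{kp}$ go to functions at distance at most $2^{(k+1)p}$. Since $L_p$ is geodesic, this extends to a $2$-Lipschitz map $g_\omega\colon\mathcal{T}_\omega\to L_p$. A finite metric tree embeds isometrically in a finite-dimensional $\ell_1$ space $Z_\omega$, and is a $1$-Lipschitz retract of every metric space containing it. So $g_\omega$ extends to a $2$-Lipschitz map on $Z_\omega$.

Let $Z$ consist of the families $z=(z_{j,\omega})$ with $z_{j,\omega}\in Z_\omega$, normed by $\sum_{j,\omega}|I_j|\,\pi_\omega\|z_{j,\omega}\|$. Let $J(f)_{j,\omega}$ be the leaf of $\mathcal{T}_\omega$ given by the value of $f$ on $I_j$. Split each $I_j$ into sets $I_{j,\omega}$ of measure $|I_j|\pi_\omega$, and identify each of these, with its normalized measure, with $[0,1]$. Define $\Gamma(z)$ to be $g_\omega(z_{j,\omega})$ on $I_{j,\omega}$. These maps have the stated properties.
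\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
One direction is Corollary~\ref{cor:main}. For the other, suppose that $L_p\oplus E$ is uniformly homeomorphic to $L_p$. Then $E$ is separable, and there are uniformly continuous maps $i\colon E\to L_p$ and $r\colon L_p\to E$ such that $r\circ i$ is the identity. Both domains are geodesic. So for some $C$, each of these maps sends points at distance $t$ to points at distance at most $C(t+1)$.

Let $F\subseteq E$ be a finite-dimensional subspace, let $N\subseteq E$ be a closed subspace of finite codimension, and let $q\colon E\to E/N$ be the quotient map. We first show that $q|_F$ factors linearly through an $L_1$-space, with a constant independent of $F$ and $N$.

Take a dense sequence $x_1=0,x_2,\dots$ in $F$. For $j\le n$ choose a simple function $a_{n,j}$ within distance $1$ of $i(nx_j)$. Then $\|r(a_{n,j})-nx_j\|\le2C$. Let $Z_n,J_n,\Gamma_n$ be given by Claim~\ref{claim:trees} for the set $\{a_{n,1},\dots,a_{n,n}\}$, translated so that $J_n(a_{n,1})=0$. Let $Z$ be the ultraproduct of the spaces $Z_n$ along a free ultrafilter $\mathcal U$. It is an $L_1$-space. Define
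\[
\alpha(x_j)=\Bigl(\tfrac1nJ_n(a_{n,j})\Bigr)_n\in Z,\qquad
\beta\bigl((z_n)_n\bigr)=\lim_{\mathcal U}\tfrac1n\,q\bigl(r(\Gamma_n(nz_n))\bigr)\in E/N .
\]
The additive errors vanish in the limit. Thus $\alpha$ is $K_pC$-Lipschitz and extends to $F$, the map $\beta$ is well defined and $2C$-Lipschitz, and $\beta\alpha=q|_F$. Replace $Z$ by a separable closed sublattice containing $\alpha(F)$. The theorem of Johnson, Maurey and Schechtman now gives a linear factorization $q|_F=b_{F,N}\,a_{F,N}$ through an $L_1$-space, with $\|a_{F,N}\|\le1$ and $\|b_{F,N}\|\le3K_pC^2$.

Order the pairs $(F,N)$ so that $F$ increases and $N$ decreases. Let $Z'$ be the ultraproduct of these $L_1$-spaces along an ultrafilter refining the order filter. The maps $a_{F,N}$ induce an operator $a\colon E\to Z'$. Each $x^*\in E^*$ eventually vanishes on $N$, so the formula $\langle bz,x^*\rangle=\lim x^*(b_{F,N}z_{F,N})$ defines an operator $b\colon Z'\to E^{**}$. The composition $ba$ is the canonical embedding.

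Composing with a projection of $E^{**}$ onto $E$, we see that the identity of $E$ factors through $Z'$. It then factors through a separable closed sublattice of $Z'$ containing $a(E)$. Such a sublattice is a separable $L_1$-space, and so is isomorphic to a complemented subspace of $L_1$. The same is therefore true of $E$.
\end{proof}

\section{The Infinite Boolean Cube Is Equivalent to the Integer Lattice}

\begin{proof}[Proof of Proposition~\ref{prop:cube}]
Let $\W_0\subset\W$ consist of the words that are constantly $1$ or constantly $-1$ on each interval $(k,k+1)$, $k\in\Z$. Such a word differs from $\sgn$ on finitely many of these intervals. So $\W_0$ is a copy of $\mathcal H$ with all distances doubled, and its charges are integers.

Let $u\in\W_0$ and $\lambda\in\Z$. Then $m_u$ and the numbers $Q_{u,\lambda}(k)$, $k\in\Z$, are integers. By \eqref{eq:inc}, the function $\rho_{u,\lambda}$ equals $1$ on $(k,k+1)$ if $u=-1$ there and $Q_{u,\lambda}(k)=0$, and equals $0$ there otherwise. Hence $T_h$ preserves $\W_0$ for every $h\in\Z$. By Claims~\ref{claim:inverse} and~\ref{claim:lip}, the map $u\mapsto(\ch(u),T_{-\ch(u)}u)$ shows that $\mathcal H\simeq\Z\times Y_0$, where $Y_0$ is the set of words in $\W_0$ of charge zero. We use $\sgn$ as the base point.

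For a pointed metric space $V$, let $V^{(\infty)}$ be the space of sequences in $V$ that are eventually equal to the base point, with the sum metric. This operation respects products and pointed bi-Lipschitz bijections. Moreover $\mathcal H^{(\infty)}=\mathcal H$ and $\Z^{(\infty)}=\Lambda=\Lambda\times\Lambda$, isometrically. Therefore
\[
\mathcal H\simeq\Lambda\times Y_0^{(\infty)}=\Lambda\times\Lambda\times Y_0^{(\infty)}\simeq\Lambda\times\mathcal H .
\]
On the other hand, $k\mapsto(\lfloor k/2\rfloor,\,k\bmod2)$ is a pointed bi-Lipschitz bijection from $\Z$ to $\Z\times\{0,1\}$. It gives $\Lambda\simeq\Lambda\times\mathcal H$.
\end{proof}

\section{Concluding Remarks and Open Problems}

\subsubsection*{Comparing different exponents.}
Theorem~\ref{thm:main} makes $L_1$ a bi-Lipschitz factor of $L_p$. If $L_p$ were also a bi-Lipschitz factor of $L_1$, the argument of Section~\ref{sec:proof} would give $L_p\simeq L_1$. We have not been able to decide this.

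\begin{problem}
Let $0<p<q\le1$. Are $L_p$ and $L_q$ uniformly homeomorphic?
\end{problem}

\subsubsection*{The limits of the method.}
Our result settles Problem~\ref{prob:main} for $0<p<1$ only. For $p=1$, Theorem~\ref{thm:main} says nothing new, and for $p>1$ inequality \eqref{eq:M1} fails. The proof also needs a non-atomic measure, since a sign must be flipped on a set of prescribed weight.

\begin{problem}
Let $0<p<1$. Is $\ell_p$ uniformly homeomorphic to $\ell_p\oplus\ell_1$?
\end{problem}

\subsubsection*{Spaces that are not complemented in their biduals.}
The proof of Theorem~\ref{thm:converse} shows, for any Banach space $E$ absorbed by $L_p$, that the embedding $E\to E^{**}$ factors through an $L_1$-space. We do not know whether this condition suffices for separable $E$. A natural test case is the kernel of a quotient map from $\ell_1$ onto $L_1$.

\end{document}
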